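\documentclass[onecolumn,nofootinbib,amsmath,amssymb,aps,pra]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On the global dynamics of planar condensates with density-dependent gauge potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A density-dependent gauge potential adds a flow-dependent pressure and a body force of dilation to the momentum-transport equation of a Bose-condensed fluid. The derivation of this equation presupposes a smooth flow of non-vanishing density. We remove both assumptions for a planar cloud of finitely many particles. For smooth multi-component gauge potentials of any strength and any polynomial growth in the density, and for scalar interactions that are bounded below, every state of finite energy has a unique finite-energy evolution for all time. The evolution depends continuously on the initial state, and smooth states remain smooth. The momentum-transport equation holds on the whole of space-time, with no additional force at vortex cores or in vacuum. No smallness or symmetry is assumed. The main step is a bound on the amplification of disturbances in terms of the particle number and the energy alone, obtained from the flux that a short-wavelength disturbance carries across a line.
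\end{abstract}

\maketitle

\section{Introduction}

The hydrodynamic equations of a superfluid follow from its wave equation by a change of variables, from the wavefunction to its modulus and phase. This change is singular wherever the density vanishes, and in particular at every vortex. For the repulsive Gross-Pitaevskii fluid the difficulty is well understood. The wave equation can be solved for all time at finite energy, and Antonelli and Marcati showed how its solutions give weak solutions of the fluid equations \cite{AM}.

Light-matter coupling allows neutral atoms to be subjected to synthetic gauge potentials \cite{Dalibard}. When collisions shift the dressed states, the vector potential comes to depend on the density $\rho$ \cite{Edmonds}, and potentials of this kind have been realised experimentally \cite{Clark,Frolian}. Buggy and \"Ohberg \cite{BO} derived the hydrodynamics of a condensate in a general multi-component potential $\bA(\rho,x)$. Their main result is a Cauchy equation of momentum transport containing a flow-dependent pressure and a body force of dilation. Later work developed this description and its transformation laws \cite{BPO,BO2}, and examined the vortices of planar condensates \cite{Butera,EN}. The Cauchy equation is derived for a smooth wavefunction, away from its zeros. Whether the flow stays smooth, whether it is determined by its initial state, and whether the equation holds through vortex cores are questions that the derivation leaves open.

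The obstacle is that the nonlinearity contains a derivative of the wavefunction. In one dimension the derivative term can be handled by a gauge transformation, and there is an extensive global theory \cite{HO,BP}. In two dimensions $\bA$ has a curl, and this route is closed. The general theory of Schr\"odinger equations with derivative nonlinearities \cite{KPV,BT} then gives short-time solutions for large data, which for cubic equations requires the Sobolev space $H^s(\R^2)$ with $s>5/2$ \cite{MMT}. Global solutions are known for small data \cite{Wang}, and Ifrim and Tataru obtain them in $H^s(\R^2)$, $s>3/2$, even for conservative quasilinear equations \cite{IT}. The energy controls only $H^1$, so it cannot be used to continue the large short-time solutions. Well-posedness for large data in $H^1$ is known for a planar derivative equation after a smoothing operator is inserted \cite{AKS}, and for the Maxwell-Schr\"odinger and Chern-Simons-Schr\"odinger systems \cite{BT2,Lim}, where the vector potential gains regularity from a field equation. A potential $\bA(\rho,x)$ has no such gain. We know of no earlier global well-posedness result for large data in this case in more than one dimension.

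In this paper we prove such a result in the plane, and deduce that the Cauchy equation of Ref.~\cite{BO} holds for all time and for every state of finite energy. Section~\ref{sec:formalism} sets out the model and the two theorems. Section~\ref{sec:dispersion} collects the dispersive bounds that every finite-energy solution obeys. Section~\ref{sec:disturbances} contains the main estimate, and Sec.~\ref{sec:dynamics} completes the proofs.

Several of the tools are borrowed. Strichartz estimates on frequency-dependent time intervals go back to Refs.~\cite{BGT,KT}. The pairing of local smoothing with a maximal function is due to Kenig, Ponce and Vega \cite{KPV}, and we use the directional form of Ionescu and Kenig \cite{IK}. Space-time bounds are derived from local conservation laws in Refs.~\cite{PV,IT}. Our contribution is a short iteration in which these bounds improve one another. It starts from the energy bound alone, and so needs neither smallness nor additional regularity.

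\section{CANONICAL FORMALISM AT FINITE ENERGY}
\label{sec:formalism}

\subsection{The nonlinear gauge potential}

We set $\hbar=m=1$, take $x\in\R^2$, and write $\rho=|\psi|^2$. As in Ref.~\cite{BO}, the gauge potential is a finite sum of real terms,
\begin{equation}
\bA(\rho,x)=\sum_n\alpha_n(\rho)\,\mathbf a_n(x),
\end{equation}
and the energy is
\begin{equation}
H=\int\Big[\tfrac12|\bD\psi|^2+\rho\,\eta(\rho)+\rho V(t,x)\Big]d^2x,\qquad \bD=\nabla-i\bA .
\label{eq:H}
\end{equation}
The following assumptions hold throughout.
\begin{itemize}
\item The real functions $\alpha_n$ and $\eta$ are smooth on $[0,\infty)$, and they and each of their derivatives grow at most polynomially. Moreover $\alpha_n(0)=0$, and $\eta$ is bounded below.
\item The fields $\mathbf a_n$ and the real potential $V$ are smooth, and bounded together with each of their derivatives.
\end{itemize}
These cover the light-dressed gas of Ref.~\cite{Edmonds}, for which $\bA=\mathbf a\rho$ and $\eta=g\rho/2$ in a suitable gauge, for any $\mathbf a$ and any $g\ge0$. They also cover higher integer powers of $\rho$, saturating potentials, Gaussian traps and moving obstacles.

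A prime denotes $\partial/\partial\rho$. We write $\partial_j$ for the total derivative with respect to $x_j$, and $\partial_j^0$ for the derivative at fixed $\rho$. Repeated indices are summed.

\subsection{The wave equation as a drift equation}

The canonical equation $i\partial_t\psi=\delta H/\delta\psi^*$ reads
\begin{equation}
i\partial_t\psi=-\tfrac12\bD^2\psi+\mu\psi,\qquad
\mu=V+(\rho\eta)'-\bA'\cdot\bJ,\qquad \bJ=\im(\psi^*\bD\psi).
\label{eq:covariant}
\end{equation}
Both $\nabla\cdot\bA$ and $\bJ$ contain $\nabla\psi^*$, but these contributions cancel, since $\tfrac i2\nabla\rho-\im(\psi^*\nabla\psi)=i\psi^*\nabla\psi$. Expanding Eq.~(\ref{eq:covariant}) therefore gives
\begin{equation}
i\partial_t\psi+\tfrac12\nabla^2\psi=i\bU\cdot\nabla\psi+W\psi,
\label{eq:drift}
\end{equation}
where
\begin{equation}
\bU=(\rho\bA)',\qquad W=V+\big(\rho\eta+\tfrac12\rho|\bA|^2\big)'+\tfrac i2\partial_j^0A_j .
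\end{equation}
For $\bA=\mathbf a\rho$ this is a planar version of the Chen-Lee-Liu equation \cite{CLL}, with cubic and quintic terms added. Two features will be important: the drift $\bU$ is real, and it vanishes quadratically with $\psi$. Regarding $\bU$ and $W$ as functions of $z\in\mathbb C\simeq\R^2$ through $\rho=|z|^2$, we have, for some $p$,
\begin{equation}
\begin{gathered}
|\bU|+|\partial^0\bU|\le C|z|^2(1+|z|)^p,\qquad |\partial_z\bU|\le C|z|(1+|z|)^p,\\
|W|+|\partial^0W|+|\partial_t^0W|+|\partial_z(Wz)|\le C(1+|z|)^p .
\end{gathered}
\label{eq:coefficients}
\end{equation}

\subsection{Finite-energy states}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, and recall that $H^1(\R^2)\subset L^q$ for $2\le q<\infty$. The states with finite particle number $\mathcal N=\|\psi\|_2^2$ and finite energy are those of $H^1$. Indeed, bounds on $\mathcal N$ and $H$ give a bound on $\|\bD\psi\|_2$, because $\eta$ and $V$ are bounded below. The pointwise inequality $|\nabla|\psi||\le|\bD\psi|$ then bounds $|\psi|$ in $H^1$, hence $\bA\psi$ in $L^2$, and hence $\nabla\psi$ in $L^2$. Thus
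\begin{equation}
\mathcal N\le B\ \text{ and }\ H\le B\quad\Longrightarrow\quad\|\psi\|_{H^1}\le C(B).
\label{eq:coercive}
\end{equation}
We shall also use the decomposition
\begin{equation}
H=\tfrac12\|\nabla\psi\|_2^2+H_1,\qquad
H_1=\int\Big[-\bA\cdot\im(\psi^*\nabla\psi)+\rho\big(\tfrac12|\bA|^2+\eta+V\big)\Big]d^2x .
\label{eq:split}
\end{equation}
The functional $H_1$ is continuous along sequences that are bounded in $H^1$ and convergent in $L^2$. Such a sequence converges in every $L^q$ with $2\le q<\infty$, so $\bA\psi$ converges strongly in $L^2$ while $\nabla\psi$ converges weakly.

By a \emph{finite-energy solution} we mean any distributional solution of Eq.~(\ref{eq:drift}) which is bounded in $H^1$ on compact time intervals. For such a solution $\partial_t\psi$ is locally bounded in $H^{-1}$, so $\psi$ is continuous in $L^2$. Pairing the equation with $\psi$ gives $d\mathcal N/dt=\int\nabla\cdot(\rho\bA)\,d^2x=0$.

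\begin{theorem}
\label{thm:global}
For every $\psi_0\in H^1(\R^2)$ there is a finite-energy solution on all of $\R$ with $\psi(0)=\psi_0$. Every finite-energy solution with the same initial value coincides with it where defined. Furthermore:

(a) The solution is continuous in $H^1$, and
\begin{equation}
H(t)=H(0)+\int_0^t\!\!\int\rho\,\partial_tV\,d^2x\,dt' .
\label{eq:balance}
\end{equation}

(b) If two solutions $\psi$ and $\tilde\psi$ have $H^1$ norms at most $R$ between the times $0$ and $t$, then
\begin{equation}
\|\psi(t)-\tilde\psi(t)\|_2\le2e^{C(R)|t|}\,\|\psi(0)-\tilde\psi(0)\|_2 .
\label{eq:Lipschitz}
\end{equation}
The map $\psi_0\mapsto\psi$ is continuous from $H^1$ to $C([-T,T];H^1)$ for every $T$.

(c) If $\psi_0\in H^s$ for an integer $s\ge2$, then $\psi$ is bounded in $H^s$ on compact time intervals. If $\psi_0$ lies in every $H^s$, then $\psi$ is smooth on $\R\times\R^2$.
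\end{theorem}

For a static potential $V$, Eqs.~(\ref{eq:coercive}) and (\ref{eq:balance}) show that one value of $R$ serves for all time.

\subsection{Cauchy's equation}

The velocity $\mathbf v=\bJ/\rho$ is singular at a vortex. Following Ref.~\cite{AM}, we use instead $\boldsymbol\Lambda=\bJ/\sqrt\rho$, with $\boldsymbol\Lambda=0$ where $\rho=0$. Where $\rho>0$ we have $\psi^*\bD\psi/|\psi|=\nabla\sqrt\rho+i\boldsymbol\Lambda$, while $\nabla\psi$ and $\nabla\sqrt\rho$ vanish almost everywhere on $\{\rho=0\}$. Hence, almost everywhere,
\begin{equation}
\re\big[(D_j\psi)^*D_k\psi\big]=\Lambda_j\Lambda_k+\partial_j\sqrt\rho\,\partial_k\sqrt\rho .
\label{eq:polar}
\end{equation}
The stress tensor and the pressure of Ref.~\cite{BO} are
\begin{equation}
\Pi_{jk}=-P\delta_{jk}-\partial_j\sqrt\rho\,\partial_k\sqrt\rho,\qquad
P=-\tfrac14\nabla^2\rho+\rho^2\eta'-\rho\,\bJ\cdot\bA' .
\end{equation}
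The density of the dilation force is $\rho^2A_k'\,\nabla\cdot\mathbf v$. We write it without dividing by $\rho$, as
\begin{equation}
\mathcal D_k=\partial_j(\rho A_k'J_j)-J_j\big[\partial_j(\rho A_k')+A_k'\partial_j\rho\big].
\label{eq:dilation}
\end{equation}
For a smooth wavefunction this equals $A_k'(\rho\nabla\cdot\bJ-\bJ\cdot\nabla\rho)$, which is the original expression wherever $\rho>0$.

\begin{theorem}
\label{thm:Cauchy}
For every $\psi_0\in H^1(\R^2)$, the solution of Theorem~\ref{thm:global} satisfies $\partial_t\rho+\nabla\cdot\bJ=0$ and
\begin{equation}
\partial_tJ_k+\partial_j(\Lambda_j\Lambda_k)=\partial_j\Pi_{jk}+\mathcal D_k-\rho\,\partial_kV+J_j\big(\partial_k^0A_j-\partial_j^0A_k\big)
\label{eq:Cauchy}
\end{equation}
in the sense of distributions on all of $\R\times\R^2$.
\end{theorem}

Where the flow is smooth and $\rho>0$, the left-hand side is $\rho(\partial_t+\mathbf v\cdot\nabla)v_k$. Equation~(\ref{eq:Cauchy}) is then the multi-component Cauchy equation of Ref.~\cite{BO}, whose coupling matrix satisfies $\gamma_{kn}A_n=\rho A_k'$.

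\section{Dispersion of the matter-field}
\label{sec:dispersion}

\subsection{Waves of bounded wavenumber}

In this section and the next, $I$ is a time interval of length at most one. We write $\|f\|_{q,q'}$ for the norm of $L^q(I;L^{q'}(\R^2))$. For $\be\in\{\pm\be_1,\pm\be_2\}$ we also use the maximal norm
\begin{equation}
\|f\|_{(\be)}^2=\int_\R\ \sup_{t\in I,\ x\cdot\be=s}|f(t,x)|^2\,ds .
\end{equation}

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $N=1,2,4,\dots$, let $f_{\le N}$ have Fourier transform $\chi(\xi/N)\hat f(\xi)$. Put $f_{>N}=f-f_{\le N}$, $f_N=f_{\le N}-f_{\le N/2}$ for $N\ge2$, and $f_1=f_{\le1}$. We use Bernstein's inequality $\|f_{\le N}\|_{q'}\le CN^{2/q-2/q'}\|f\|_q$, for $q\le q'$, and its one-dimensional counterpart.

\begin{lemma}
\label{lem:free}
Let $i\partial_tu+\tfrac12\nabla^2u=F$ on $I$, with $\hat u$ supported in $|\xi|\le2N$. Suppose that $\|u\|_{\infty,2}\le B$ and $\|F\|_{1,2}\le\nu B$, where $\nu\ge1$. Then, for $2<q<\infty$,
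\begin{equation}
\|u\|_{q,\infty}\le C_qN^{1-2/q}\nu^{1/q}B,\qquad
\|u\|_{(\be)}\le C\,(N\nu\log2N)^{1/2}B .
\label{eq:free}
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $F=0$ and $\nu=1$. The Strichartz estimate \cite{Cazenave} states that $\|u\|_{q,q'}\le C_qB$ when $1/q+1/q'=1/2$ and $q>2$. Bernstein's inequality then gives the first bound.

For the second we take $\be=\be_1$. By the $TT^*$ argument and Young's inequality in $x_1$, it suffices to show that
\begin{equation}
\int\sup_{|t|\le1,\,x_2}|\mathcal K|\,dx_1\le CN\log2N,\qquad
\mathcal K(t,x)=\int e^{ix\cdot\xi-it|\xi|^2/2}\chi(\xi/2N)^2\,d^2\xi .
\end{equation}
If $|x_1|\ge8N|t|$, two integrations by parts in $\xi_1$ give $|\mathcal K|\le CN^2(1+N|x_1|)^{-2}$. Otherwise $|x_1|\le8N$, and the $L^1\to L^\infty$ decay of the free propagator gives $|\mathcal K|\le C\min(N^2,|t|^{-1})\le C\min(N^2,N/|x_1|)$. Integrating these bounds proves the claim.

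In general, divide $I$ into at most $2\nu$ intervals, on each of which $\int\|F\|_2\,dt\le B$. By Duhamel's formula and Minkowski's inequality, the bounds with $\nu=1$ hold on each interval. Summing their $q$th powers, or their squares, gives Eq.~(\ref{eq:free}).
\end{proof}

\subsection{The condensate wavefunction}

From now on, $X\lesssim Y$ means $X\le CY$, where $C$ may depend on the model, on the exponents, and on a bound $R$ for the $H^1$ norms of the solutions. It does not depend on $I$ or $N$.

\begin{lemma}
\label{lem:condensate}
Let $\psi$ be a finite-energy solution on $I$ with $\|\psi(t)\|_{H^1}\le R$. For $2<q<\infty$ and $\epsilon>0$,
\begin{equation}
\|\psi_N\|_{q,\infty}\lesssim N^{-1/q+\epsilon},\qquad \|\psi_N\|_{(\be)}\lesssim N^\epsilon .
\label{eq:dyadic}
\end{equation}
Consequently,
\begin{equation}
\|\psi\|_{q,\infty}\lesssim1,\qquad
\|\psi_{>N}\|_{2,\infty}\lesssim N^{-1/2+\epsilon},\qquad
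\|\psi_{\le N}\|_{(\be)}\lesssim N^\epsilon .
\label{eq:condensate}
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\epsilon$ is small. By Eq.~(\ref{eq:coefficients}), $W\psi$ is bounded in $L^2$ and $\bU$ is bounded in $L^{2/\epsilon}$. Thus $\bU\cdot\nabla\psi$ is bounded in $L^{2/(1+\epsilon)}$, and Bernstein's inequality shows that the right-hand side $F$ of Eq.~(\ref{eq:drift}) obeys $\|F_N\|_{\infty,2}\lesssim N^\epsilon$. Lemma~\ref{lem:free} applies to $\psi_N$ with $B=CN^{-1}$ and $\nu=N^{1+\epsilon}$, and gives Eq.~(\ref{eq:dyadic}). Summation over $N$ gives Eq.~(\ref{eq:condensate}), where for the second bound we take $q$ close to $2$ and use $|I|\le1$.
\end{proof}

\section{Disturbances of the condensate}
\label{sec:disturbances}

\subsection{The wave equation of a disturbance}

Let $\psi$ and $\tilde\psi$ be two finite-energy solutions on $I$, possibly equal, with $H^1$ norms at most $R$. Their drifts are $\bU$ and $\tilde\bU$. Define
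\begin{equation}
\Phi=|\psi|+|\tilde\psi|,\qquad
\Gamma=\Phi+|\nabla\psi|+|\nabla\tilde\psi|,\qquad
\Theta(t)=C_0\big(1+\|\Phi(t)\|_\infty\big)^{p+2},
\end{equation}
where $C_0\ge1$ is a large constant depending only on the model. Equations~(\ref{eq:coefficients}) and (\ref{eq:condensate}) give
\begin{equation}
|\bU|\le\Theta\min(1,\Phi),\qquad|\nabla\bU|\le\Theta\Phi\Gamma,\qquad
\|\Gamma\|_{\infty,2}\lesssim1,\qquad\|\Theta\|_{L^q(I)}\lesssim1\quad(q<\infty),
\label{eq:basic}
\end{equation}
and the same bounds hold for $\tilde\bU$.

We call $w\in L^\infty(I;L^2)$, with at most three complex components, a \emph{disturbance} if
\begin{equation}
i\partial_tw+\tfrac12\nabla^2w=i\partial_j(U_jw)+G,\qquad|G|\le\Theta(1+\Phi\Gamma)|w|,
\label{eq:disturbance}
\end{equation}
or if the same holds with $\tilde\bU$ in place of $\bU$. The two cases are treated identically. Constant multiples of a disturbance are disturbances. We need three examples, and in each the bound on $G$ follows from Eq.~(\ref{eq:coefficients}) once $C_0$ is large enough.

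(i) The difference $w=\psi-\tilde\psi$ is a disturbance, with
\[
G=-i(\nabla\cdot\bU)w+i(\bU-\tilde\bU)\cdot\nabla\tilde\psi+W\psi-\tilde W\tilde\psi .
\]

(ii) The triple $(\psi,\partial_1\psi,\partial_2\psi)$ is a disturbance, as is the corresponding triple for $\tilde\psi$. The source for the component $\psi$ is $-i(\nabla\cdot\bU)\psi+W\psi$, and that for $\partial_k\psi$ is
\[
-i(\nabla\cdot\bU)\partial_k\psi+i\partial_k\bU\cdot\nabla\psi+\partial_k(W\psi).
\]
This differentiation is valid in distributions, because $\psi\in H^1$ and $\bU\in H^1\cap L^\infty$ at almost every time.

(iii) If $\psi$ is bounded in every $H^s$, then $(\psi,\partial_t\psi)$ is a disturbance, by the same formula with $\partial_t$ in place of $\partial_k$.

The difficulty in Eq.~(\ref{eq:disturbance}) is the product $\Gamma|w|$ of two functions which are only square integrable. It is, however, multiplied by $\Phi$. Short waves travel quickly and spend little time where $\Phi$ is appreciable, and we shall show that this is enough.

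Write $f^y(t,x)=f(t,x-y)$, and fix $r=200/99$, so that $1-2/r=0.01$. We consider two properties, each required for all $N$ and for every disturbance with $\|w\|_{\infty,2}\le1$:
\begin{align}
(\mathrm S_\beta):&\qquad\sup_{y\in\R^2}\|\Phi^yw_{>N}\|_{2,2}\lesssim N^{-\beta},\\
(\mathrm T_\lambda):&\qquad\|w_{\le N}\|_{r,\infty}\lesssim N^\lambda .
\end{align}
The first limits the overlap of short waves with the cloud, and the second limits the peak amplitude. Property $\mathrm S_0$ follows from $\|\Phi\|_{2,\infty}\lesssim1$, and $\mathrm T_1$ from Bernstein's inequality. Our aim is to reach $\beta>\lambda$. In the next two proofs we take $\|w\|_{\infty,2}\le1$ and $N\ge8$; smaller $N$ are covered by $\mathrm S_0$ and $\mathrm T_1$.

\subsection{Peak amplitude}

\begin{lemma}
\label{lem:peak}
If $\mathrm S_\beta$ and $\mathrm T_\lambda$ hold with $\beta\ge0$ and $0<\lambda\le1-\beta$, then $\mathrm T_{\lambda'}$ holds with $\lambda'=0.01+(1-\beta)/2$.
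\end{lemma}

\begin{proof}
We estimate the source $F_N=i\partial_j(U_jw)_N+G_N$ in the equation for $w_N$. The product $\bU_{\le N/8}\,w_{\le N/8}$ has wavenumbers at most $N/2$, so it does not contribute. Since $\|\bU_{>N/8}\|_2\lesssim N^{-1}\|\nabla\bU\|_2\lesssim N^{-1}\Theta^2$, we obtain
\begin{align}
\|\partial_j(U_jw)_N\|_{1,2}
&\lesssim N\|\bU w_{>N/8}\|_{1,2}+N\|\bU_{>N/8}\,w_{\le N/8}\|_{1,2}\nonumber\\
&\lesssim N\|\Theta\|_{L^2}\|\Phi w_{>N/8}\|_{2,2}+\|\Theta^2\|_{L^2}\|w_{\le N/8}\|_{r,\infty}
\lesssim N^{1-\beta}+N^\lambda .
\end{align}
Next write $G=G'+G''$, where
\[
|G'|\le\Theta|w|+\Theta\Phi\Gamma|w_{\le N}|,\qquad|G''|\le\Theta\Phi\Gamma|w_{>N}| .
\]
Then $\|G'\|_{1,2}\lesssim N^\lambda$ by $\mathrm T_\lambda$. By Bernstein's inequality and $\mathrm S_\beta$,
\begin{equation}
\|G''_N\|_{1,2}\lesssim N\|G''\|_{1,1}\le N\|\Theta\|_{L^2}\|\Gamma\|_{\infty,2}\|\Phi w_{>N}\|_{2,2}\lesssim N^{1-\beta}.
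\end{equation}
Altogether $\|F_N\|_{1,2}\lesssim N^{1-\beta}$. Lemma~\ref{lem:free} gives $\|w_N\|_{r,\infty}\lesssim N^{0.01+(1-\beta)/r}\le N^{\lambda'}$, and summation completes the proof.
\end{proof}

\subsection{Flux across a line}

\begin{lemma}
\label{lem:flux}
If $\mathrm S_\beta$ and $\mathrm T_\lambda$ hold with $0\le\beta\le\lambda<1$, then $\mathrm S_{\beta'}$ holds for every $0<\beta'<(1+\beta-\lambda)/2$.
\end{lemma}

\begin{proof}
A smooth angular partition of unity splits $w_N$ into four pieces, one for each $\be\in\{\pm\be_1,\pm\be_2\}$. Each piece has the form $u=k*w$, where $\hat k$ is supported in $\{N/2\le|\xi|\le2N,\ \xi\cdot\be\ge N/4\}$ and
\begin{equation}
\int\big(|k(z)|+|z||\nabla k(z)|\big)\,d^2z\le C .
\label{eq:kernel}
\end{equation}
Since $u=k*w_{>N/4}=k*w_{\le2N}$, the hypotheses imply
\begin{equation}
\sup_y\|\Phi^yu\|_{2,2}\lesssim N^{-\beta},\qquad\|u\|_{r,\infty}\lesssim N^\lambda .
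\label{eq:ubounds}
\end{equation}

\emph{The continuity equation.} We have $k*\partial_j(U_jw)=\bU\cdot\nabla u+K$, where
\begin{equation}
K(x)=\int\partial_jk(z)\,\big[U_j(x-z)-U_j(x)\big]\,w(x-z)\,d^2z .
\end{equation}
Because $\bU$ is real, Eq.~(\ref{eq:disturbance}) gives
\begin{equation}
\partial_t|u|^2+\nabla\cdot\big[\im(u^*\nabla u)-\bU|u|^2\big]=\Sigma,\qquad
\Sigma=-(\nabla\cdot\bU)|u|^2+2\re\big[u^*(K-i\,k*G)\big],
\label{eq:continuity}
\end{equation}
with a sum over components understood. We insert $|\bU(x-z)-\bU(x)|\le|z|\int_0^1|\nabla\bU(x-\sigma z)|\,d\sigma$ in $K$, and bound one factor of $u$ in the first term of $\Sigma$ by $|k|*|w|$. Equations~(\ref{eq:basic}) and (\ref{eq:kernel}) then yield
\begin{equation}
\|\Sigma\|_{1,1}\lesssim1+\sup_{y,z}\int_I\!\int\Theta\,\Phi^y\,\Gamma^y\,|w^z|\,|u|\,d^2x\,dt .
\end{equation}
Split $w=w_{>N}+w_{\le N}$. Since $1/200+1/2+1/r=1$, the integral is at most
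\begin{equation}
\|\Theta\|_{L^{200}}\|\Gamma\|_{\infty,2}
\Big(\|\Phi^{y-z}w_{>N}\|_{2,2}\|u\|_{r,\infty}+\|\Phi^yu\|_{2,2}\|w_{\le N}\|_{r,\infty}\Big)\lesssim N^{\lambda-\beta}.
\end{equation}
We integrate Eq.~(\ref{eq:continuity}) over $I\times\{x\cdot\be>s\}$ and use $\|u\|_{\infty,2}\lesssim1$. Uniformly in $s$, this gives
\begin{equation}
\Big|\int_I\int_{x\cdot\be=s}\be\cdot\big[\im(u^*\nabla u)-\bU|u|^2\big]\,d\ell\,dt\Big|\lesssim N^{\lambda-\beta}.
\label{eq:flux}
\end{equation}

\emph{From flux to density.} Let $f(s)$ be the restriction of $u$ to $I\times\{x\cdot\be=s\}$, viewed as an element of $L^2(I\times\R)$, and put $h=\sup_s\|f(s)\|^2$. At each time the integral of $|u|^2$ along a line is at most $CN$, by Bernstein's inequality, so $h$ is finite.

The spectrum of $f$ lies in $[N/4,2N]$, so that of $f_0(s)=e^{-9iNs/8}f(s)$ lies in $[-7N/8,7N/8]$. A bounded function with spectrum in $[-\omega,\omega]$ satisfies $\sup|df_0/ds|\le\omega\sup|f_0|$ \cite{Boas}. This extends to Hilbert-space values on pairing with unit vectors. Hence
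\begin{equation}
\int_I\int_{x\cdot\be=s}\be\cdot\im(u^*\nabla u)\,d\ell\,dt
=\tfrac98N\|f(s)\|^2+\im\Big\langle f_0,\frac{df_0}{ds}\Big\rangle
\ge\tfrac98N\|f(s)\|^2-\tfrac78Nh .
\end{equation}
The supremum of the right-hand side over $s$ is $Nh/4$. For the drift term we use $|\bU|\le\Theta\le N/8+2\Theta^2/N$, which gives
\begin{equation}
\int_I\int_{x\cdot\be=s}|\bU||u|^2\,d\ell\,dt\le\tfrac18Nh+C\int_I\Theta^2\,dt .
\end{equation}
Equation~(\ref{eq:flux}) therefore implies $h\lesssim N^{-1+\lambda-\beta}$.

\emph{Overlap with the cloud.} By Lemma~\ref{lem:condensate}, for every $y$,
\begin{equation}
\|\psi^yu\|_{2,2}\le\|\psi_{\le N}\|_{(\be)}\,h^{1/2}+\|\psi_{>N}\|_{2,\infty}\|u\|_{\infty,2}
\lesssim N^{-(1+\beta-\lambda)/2+\epsilon}.
\end{equation}
The same holds for $\tilde\psi$. Summing over the four directions and over the dyadic pieces of $w_{>N}$ proves $\mathrm S_{\beta'}$.
\end{proof}

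\subsection{Amplification of a disturbance}

We start from $\mathrm S_0$ and $\mathrm T_1$ and apply the two lemmas alternately:
\begin{equation}
\mathrm T_{0.51}\ \text{(Lemma~\ref{lem:peak})},\qquad
\mathrm S_{0.24}\ \text{(Lemma~\ref{lem:flux})},\qquad
\mathrm T_{0.39}\ \text{(Lemma~\ref{lem:peak})},\qquad
\mathrm S_{0.42}\ \text{(Lemma~\ref{lem:flux})}.
\label{eq:chain}
\end{equation}
The two applications of Lemma~\ref{lem:flux} allow any $\beta'<0.245$ and any $\beta'<0.425$, respectively. Since $0.42>0.39$, the decay of the overlap now outweighs the growth of the peak amplitude.

\begin{proposition}
\label{prop:main}
Every disturbance satisfies
\begin{equation}
\|\Theta(1+\Phi\Gamma)w\|_{1,2}\lesssim|I|^{1/400}\|w\|_{\infty,2}.
\label{eq:main}
\end{equation}
There is a time $\tau(R)>0$ such that, if $|I|\le\tau(R)$ and the disturbance is also bounded in $H^1$, then
\begin{equation}
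\|w\|_{\infty,2}\le2\|w(t_0)\|_2\qquad\text{for every }t_0\in I .
\label{eq:doubling}
\end{equation}
\end{proposition}

\begin{proof}
Normalise $\|w\|_{\infty,2}=1$, and note that $\|\Theta\|_{L^{200}}\le|I|^{1/400}\|\Theta\|_{L^{400}}\lesssim|I|^{1/400}$. This bounds the term $\Theta w$ in Eq.~(\ref{eq:main}). For the other term it suffices to bound $\Theta\Phi fw$, where $f$ is $\psi$, $\tilde\psi$ or one of their first derivatives. By example (ii), $f$ obeys $\mathrm S_{0.42}$ and $\mathrm T_{0.39}$, as does $w$. The telescoping identity
\begin{equation}
fw=f_{\le1}w+f_{>1}w_{\le1}+\sum_{N\ge2}\big(f_{>N/2}\,w_N+f_N\,w_{>N}\big)
\end{equation}
holds in $L^1(\R^2)$ at each time. In the first two terms one factor is uniformly bounded, so they contribute at most $C\|\Theta\|_{L^2}\|\Phi\|_{2,\infty}\lesssim|I|^{1/400}$. The sum contributes at most
\begin{equation}
\|\Theta\|_{L^{200}}\sum_{N\ge2}\Big(\|\Phi f_{>N/2}\|_{2,2}\|w_N\|_{r,\infty}+\|f_N\|_{r,\infty}\|\Phi w_{>N}\|_{2,2}\Big)
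\lesssim|I|^{1/400}\sum_{N\ge2}N^{-0.03}.
\end{equation}
The dyadic series converges, which proves Eq.~(\ref{eq:main}).

If $w$ is bounded in $H^1$, then $\partial_tw\in L^1(I;H^{-1})$, and we may pair Eq.~(\ref{eq:disturbance}) with $w$:
\begin{equation}
\frac d{dt}\|w\|_2^2=\int\big[(\nabla\cdot\bU)|w|^2+2\im(w^*G)\big]\,d^2x .
\end{equation}
By Eqs.~(\ref{eq:basic}) and (\ref{eq:main}), $\|w\|_{\infty,2}^2\le\|w(t_0)\|_2^2+C|I|^{1/400}\|w\|_{\infty,2}^2$. Choosing $\tau\le1$ with $C\tau^{1/400}\le3/4$ gives Eq.~(\ref{eq:doubling}).
\end{proof}

\section{Dynamics of the condensate}
\label{sec:dynamics}

\subsection{Existence, uniqueness and energy balance}

We now prove Theorem~\ref{thm:global}. Applying Eq.~(\ref{eq:doubling}) to $w=\psi-\tilde\psi$ on successive intervals of length $\tau(R)$ gives Eq.~(\ref{eq:Lipschitz}), and with it uniqueness.

Existence follows from a standard compactness argument \cite{Cazenave}. Let $Q_n$ be the orthogonal projection onto wavenumbers $|\xi|\le n$, and consider
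\begin{equation}
i\partial_t\psi^{(n)}=Q_n\frac{\delta H}{\delta\psi^*}\big[\psi^{(n)}\big],\qquad\psi^{(n)}(0)=Q_n\psi_0 .
\label{eq:Galerkin}
\end{equation}
This is a locally Lipschitz ordinary differential equation on $Q_nL^2$. It is Hamiltonian, so its solutions conserve $\mathcal N$ and satisfy Eq.~(\ref{eq:balance}). By Eq.~(\ref{eq:coercive}) they exist for all time. On compact time intervals they are bounded in $H^1$, with time derivatives bounded in $H^{-1}$, uniformly in $n$.

By the Rellich and Arzel\`a-Ascoli theorems, a subsequence converges in $L^2_{\rm loc}$, locally uniformly in time, to a function $\psi$. At each time the convergence also holds weakly in $H^1$ and strongly in $L^q_{\rm loc}$ for all $q<\infty$. The drift and the term $W\psi$ therefore converge strongly in $L^2_{\rm loc}$, while the gradient converges weakly. It follows that $\psi$ is a global finite-energy solution with $\psi(0)=\psi_0$.

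Since $\psi$ conserves $\mathcal N$, we have $\|\psi^{(n)}(t)\|_2\to\|\psi(t)\|_2$, so the convergence is strong in $L^2$. The continuity of $H_1$ and the weak lower semicontinuity of $\|\nabla\psi\|_2$ give Eq.~(\ref{eq:balance}) with $\le$ in place of $=$, for either sign of $t$. We now repeat the construction starting from $\psi(t)$ at time $t$. By uniqueness it reproduces $\psi$, and evaluating it at time $0$ gives the opposite inequality. This proves Eq.~(\ref{eq:balance}).

Finally, let $\psi_0^{(n)}\to\psi_0$ in $H^1$ and $t_n\to t$, and let $\psi^{(n)}$ now denote the exact solutions with these initial values. By Eq.~(\ref{eq:Lipschitz}), $\psi^{(n)}(t_n)\to\psi(t)$ in $L^2$, and the sequence is bounded in $H^1$. The energies converge by Eq.~(\ref{eq:balance}), and so do the values of $H_1$. By Eq.~(\ref{eq:split}) the norms of the gradients converge, and hence $\psi^{(n)}(t_n)\to\psi(t)$ in $H^1$. This proves both continuity in time and the continuous dependence in part (b).

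\subsection{Persistence of smoothness}

Suppose first that $\psi_0$ lies in every $H^s$. For integers $s\ge3$, solutions of Eq.~(\ref{eq:Galerkin}), and solutions of Eq.~(\ref{eq:drift}) that are bounded in every Sobolev space, satisfy
\begin{equation}
\Big|\frac d{dt}\|\psi\|_{H^s}^2\Big|\le C_s(\|\psi\|_\infty)\,\big(1+\|\nabla\psi\|_\infty\big)\,\|\psi\|_{H^s}^2 ,
\label{eq:tame}
\end{equation}
with $C_s(\cdot)$ increasing and independent of $n$. To see this, apply a derivative $\partial^\alpha$ with $|\alpha|\le s$ and pair with $\partial^\alpha\psi$. Since $\bU$ is real, the leading drift term integrates to $-\int(\nabla\cdot\bU)|\partial^\alpha\psi|^2$. The other terms are controlled by the Moser estimates \cite{Taylor},
\begin{equation}
\begin{gathered}
\|[\partial^\alpha,\bU]\cdot\nabla\psi\|_2\le C\big(\|\nabla\bU\|_\infty\|\psi\|_{H^s}+\|\bU\|_{H^s}\|\nabla\psi\|_\infty\big),\\
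\|\bU\|_{H^s}+\|W\psi\|_{H^s}\le C(\|\psi\|_\infty)\|\psi\|_{H^s}.
\end{gathered}
\end{equation}
The $H^3$ norm controls $\|\psi\|_\infty$ and $\|\nabla\psi\|_\infty$. Thus Eq.~(\ref{eq:tame}) bounds the approximations in every $H^s$, for a time depending only on $\|\psi_0\|_{H^3}$. The solution inherits these bounds, and keeps them for as long as its $H^3$ norm stays bounded.

Consider any interval $[0,T_1)$ on which this is the case locally, with $T_1\le T$. Applying Eq.~(\ref{eq:doubling}) to example (iii) bounds $\|\partial_t\psi\|_2$ there in terms of $T$ and $\|\psi_0\|_{H^2}$. The wave equation gives
\begin{equation}
\|\nabla^2\psi\|_2\lesssim\|\partial_t\psi\|_2+\|\bU\|_4\|\nabla\psi\|_4+1\lesssim\|\partial_t\psi\|_2+\|\psi\|_{H^2}^{1/2}+1 .
\end{equation}
Hence $\|\psi\|_{H^2}$, and with it $\|\psi\|_\infty$, is bounded in terms of the same quantities. The right-hand side of Eq.~(\ref{eq:drift}) is then bounded in $H^1$. Lemma~\ref{lem:free} applies to $\psi_N$ with $B=CN^{-2}$ and $\nu=N$, and gives $\|\nabla\psi_N\|_{4,\infty}\le CN^{-1/4}$ on each unit interval. Summing over $N$ bounds $\int_0^{T_1}\|\nabla\psi\|_\infty\,dt$.

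Gr\"onwall's inequality applied to Eq.~(\ref{eq:tame}) now bounds every $H^s$ norm on $[0,T_1)$, in terms of $T$ and $\|\psi_0\|_{H^s}$ only. The solution therefore lies in every $H^s$ for all $t>0$, and by the same argument for all $t<0$. Smoothness in time follows from the equation. For general $\psi_0\in H^s$ we apply these bounds to the data $Q_n\psi_0$ and pass to the limit using part (b). This completes the proof of Theorem~\ref{thm:global}.

\subsection{Momentum transport through vortices and vacuum}

It remains to prove Theorem~\ref{thm:Cauchy}. We begin with a smooth solution, which may have zeros. Equation~(\ref{eq:covariant}) is a Schr\"odinger equation with smooth real potentials $\bA$ and $\mu$, so $\partial_t\rho+\nabla\cdot\bJ=0$. Differentiating $J_k=\im(\psi^*D_k\psi)$ and using $[D_k,D_j]=-i(\partial_kA_j-\partial_jA_k)$ gives the Lorentz force law
\begin{equation}
\partial_tJ_k+\partial_j\re\big[(D_j\psi)^*D_k\psi\big]-\tfrac14\partial_k\nabla^2\rho
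=-\rho\,\partial_k\mu-\rho\,\partial_tA_k+J_j(\partial_kA_j-\partial_jA_k).
\label{eq:Lorentz}
\end{equation}
By the chain rule and the continuity equation,
\begin{align}
-\rho\,\partial_k\mu+J_j\partial_kA_j&=-\rho\,\partial_kV-\partial_k\big(\rho^2\eta'-\rho\,\bJ\cdot\bA'\big)+J_j\partial_k^0A_j,\\
-\rho\,\partial_tA_k-J_j\partial_jA_k&=\mathcal D_k-J_j\partial_j^0A_k .
\end{align}
Together with Eq.~(\ref{eq:polar}), these turn Eq.~(\ref{eq:Lorentz}) into Eq.~(\ref{eq:Cauchy}). No step divides by $\rho$.

For $\psi_0\in H^1$, let $\psi^{(n)}$ be the exact solution with initial value $Q_n\psi_0$. By Theorem~\ref{thm:global} it is smooth for all time and converges to $\psi$ in $C([-T,T];H^1)$. On each unit interval, Bernstein's inequality and Eq.~(\ref{eq:dyadic}) give
\begin{equation}
\|(\psi^{(n)}-\psi)_N\|_{q,\infty}\lesssim\min\big(N\|\psi^{(n)}-\psi\|_{\infty,2},\ N^{-1/(2q)}\big).
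\end{equation}
By dominated convergence in $N$, the solutions converge in $L^q_tL^\infty_x$ for every finite $q$.

We combine the two stress terms of Eq.~(\ref{eq:Cauchy}) by Eq.~(\ref{eq:polar}), and write $\mathcal D_k$ as in Eq.~(\ref{eq:dilation}). Every term of the two fluid equations is then a sum of expressions $b(\psi,t,x)f_1f_2$, or of derivatives of such expressions. Here $f_1$ and $f_2$ are among $\psi$, $\psi^*$ and their first spatial derivatives, and $b$ is smooth, with $b$ and $\partial_zb$ of polynomial growth in $\psi$. The factors $f_1$ and $f_2$ converge in $L^\infty_tL^2_x$, and $b$ converges in $L^1_tL^\infty_x$. Each expression therefore converges in $L^1([-T,T]\times\R^2)$. Both equations pass to the limit, which proves Theorem~\ref{thm:Cauchy}.

\section{CONCLUSION}

In a planar cloud whose scalar interaction is bounded below, a smooth density-dependent gauge potential cannot produce a singularity in the wavefunction, however strong the potential and however large the initial state. Every state of finite energy evolves uniquely for all time. In a static external potential, the exponential rate at which two evolutions can separate in $L^2$ is bounded in terms of their particle numbers and energies. The Cauchy equation of Buggy and \"Ohberg holds throughout the evolution, including when vortices are created or annihilated. Once the dilation force is written as in Eq.~(\ref{eq:dilation}), no further force is needed on the set where the density vanishes.

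The uniqueness statement concerns the wavefunction; we make no such claim for arbitrary weak solutions of the fluid equations. The argument uses the decay of the cloud at infinity, through the maximal norm, and so does not cover a periodic box or a uniform background. Unbounded traps and external magnetic fields also lie outside our assumptions. In three dimensions, the derivative term for $\bA=\mathbf a\rho$ is critical for the energy under scaling. Global regularity for large data in that case is not addressed by the present method.

\end{document}
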